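\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathcal C}
\newcommand{\Xc}{\mathcal X}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\underline{1}}
\newcommand{\ot}{\otimes}
\newcommand{\va}{\varepsilon}
\newcommand{\Id}{{\rm Id}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Counting separable algebras]{Counting Frobenius and separable algebras in unitary tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

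\begin{abstract}
It is shown that a connected separable algebra of dimension $n$ in a unitary tensor category has at most $n^{\log_2n+9}$ subalgebras, and that a unitary fusion category of dimension $n$ contains at most $n^{2\log_2n+19}$ connected separable algebras up to isomorphism. Quasi-polynomial bounds follow for module categories, tensor functors, intermediate subfactors, and for coideal subalgebras and Galois objects of Kac algebras. The order of growth of the exponents is optimal.
\end{abstract}

\maketitle

\section*{Introduction}
Bulacu, Caenepeel and Torrecillas \cite{bct} trace the Frobenius and separability properties of the forgetful functor on entwined modules back to Frobenius and separable (co)algebras in a monoidal category, with the representations of a quasi-Hopf algebra as the intended example. Once the problem has been transferred to such algebras, one wants to know how many of them a given category contains. They govern much more than entwined modules: module categories, tensor functors, Galois objects, coideal subalgebras and subfactors can all be described by them.

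The basic answers are finiteness theorems. By Ocneanu rigidity \cite{eno}, a complex fusion category has finitely many indecomposable module categories, and there are finitely many tensor functors between two fusion categories. Watatani \cite{wat} proved that an irreducible subfactor of finite index has finitely many intermediate subfactors. Izumi and Kosaki \cite{ik} proved the finiteness of their second cohomology of a subfactor, and Etingof and Walton \cite{ew} that of the set of coideal subalgebras of a semisimple Hopf algebra.

The size of these finite sets is less well understood. A group of order $n$ has at most $n^{\log_2n}$ subgroups, since every subgroup has a generating set of at most $\log_2n$ elements. This argument has no direct analogue in a tensor category, where there are no elements to count. Longo \cite{longo} bounded the number of intermediate subfactors by $(n^2)^{n^2}$, where $n$ is the index, and asked for an improvement. Bakshi, Das, Liu and Ren \cite{bdlr} obtained $9^n$ by a sphere packing argument. Explicit bounds for separable subalgebras that need no unitary structure were given recently by Azzouz, Ghosh and Palcoux \cite{agp}. To our knowledge, all general bounds obtained so far are at least exponential.

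Our aim is to show that, in unitary tensor categories, the growth is the same as for finite groups. We replace generators by vectors. To each algebra we attach a unit vector in every term of a sequence of Hilbert spaces. Vectors of different algebras become orthogonal far out in the sequence. On the other hand, one linear map, the same for all the algebras, approximately produces the next vector from the previous one, and the error decreases exponentially. So the algebras are already told apart after logarithmically many steps, and their number is bounded by the dimension of the space reached at that point.

The maps in question are averages over the subsets of a finite set. The underlying idea, that subproducts of random elements of a group are pairwise independent, goes back to Erd\H os and R\'enyi \cite{er}. Moore and Russell \cite{mr} used a version of it for group representations in the hidden subgroup problem. Our use of surfaces of growing genus is inspired by Dunfield and Thurston \cite{dt}.

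Section \ref{se:1} collects what we need about separable algebras and convolution, and Section \ref{se:2} contains the counting principle. In Section \ref{se:3} we apply it to iterated Casimir elements. The outcome is Theorem \ref{th:sub}: a connected separable algebra of dimension $n$ has at most $n^{\log_2r+9}$ subalgebras of dimension at most $r$. In Section \ref{se:4} we count algebras that do not lie in a common algebra. The main result, Theorem \ref{th:main}, gives the bound $n^{2\log_2n+19}$ for a unitary fusion category of dimension $n$. Applications, and examples showing that the exponents have the right order, are in Section \ref{se:5}.

Unitarity is used in an essential way, and we do not obtain these bounds for arbitrary fusion categories. The results cover all subfactors, all finite dimensional Kac algebras, and all weakly group-theoretical semisimple quasi-Hopf algebras.

\section{Preliminaries}\label{se:1}
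\subsection{Unitary tensor categories}
\subsubsection*{Traces and dimensions}
Throughout, $\Cc$ is a unitary tensor category: a (strict) rigid $C^*$-tensor category with simple unit object $\one$, closed under direct sums and subobjects. It is semisimple, and the spaces $\Cc(X,Y)$ are finite dimensional. The standard dualities make $\Cc$ spherical, with a faithful positive trace $\tr$. We write $f^*$ for the adjoint of a morphism $f$, $\|f\|_2^2=\tr(f^*f)$ and $d(X)=\tr(\Id_X)$. A nonzero object has $d(X)\geq1$. If $\Cc$ has finitely many simple objects $X$ up to isomorphism, it is a unitary fusion category, of dimension $\sum_Xd(X)^2$.

\subsubsection*{Frobenius and separable algebras}
An algebra $(A,m,\eta)$ in $\Cc$ is connected if $\dim\Cc(\one,A)=1$, and separable if $m$ has an $A$-bilinear section. Put $\Delta=m^*$ and $\va=\eta^*$. We call $A$ a Q-system if
\[
m\Delta=\Id_A,\qquad (m\ot A)(A\ot\Delta)=\Delta m=(A\ot m)(\Delta\ot A).
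\]
A Q-system is separable and Frobenius, with Casimir element $\Delta\eta$. We will use two known facts.
\begin{itemize}
\item Every separable algebra in $\Cc$ is isomorphic to a Q-system \cite{gyz}.
\item If a Q-system is connected, then $\Delta\eta$ and $\va m$ form a standard duality of $A$ with itself, see \cite[Sec.~2]{ny}. Thus $A$ is a symmetric Frobenius algebra, and $\va\eta=d(A)$.
\end{itemize}
The category of right modules over a separable algebra is semisimple, and the right $A$-linear endomorphisms of $A$ form the space $\Cc(\one,A)$. Hence a connected separable algebra is simple as a right module over itself, and likewise on the left. Subalgebras are always unital, and are regarded as subobjects.

\subsection{The convolution algebra}\label{se:conv}
The formulas in this Subsection are familiar in subfactor theory, compare \cite{jlw}. Let $A$ and $A'$ be connected Q-systems, of dimensions $a$ and $a'$. For $f,g\in\Cc(A,A')$, let $f^\vee\in\Cc(A',A)$ be the transpose of $f$, and put
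\[
f\star g=m'(f\ot g)\Delta,\qquad f^\dagger=(f^\vee)^*,\qquad\omega(f)=\va'f\eta.
\]
The product $\star$ is associative, with unit $\eta'\va$, and $\dagger$ is an antilinear involution reversing it. As the dualities are standard,
\begin{equation}\label{eq:omega}
\omega(f\star g)=\tr(f^\vee g)=\omega(g\star f),\qquad\omega(f^\dagger\star g)=\tr(f^*g).
\end{equation}
So $(\Cc(A,A'),\star,\dagger)$ is a finite dimensional $C^*$-algebra with faithful trace $\omega$. We call it the convolution algebra.

\begin{lemma}\label{le:conv}
For $x,y\in\Cc(A,A)$, we have
\begin{equation}\label{eq:conv}
x\star\Id_A=\Id_A\star x=\frac{\tr(x)}a\,\Id_A,\qquad\tr(x\star y)=\frac{\tr(x)\tr(y)}a.
\end{equation}
A simple object $X$ has multiplicity at most $d(X)$ in $A$. In particular, $\dim\Cc(A,A)\leq a$.
\end{lemma}

\begin{proof}
$x\star\Id_A$ is right $A$-linear and $\Id_A\star x$ is left $A$-linear, so both are scalars. We find these scalars by applying $\omega$. The second formula follows from $\tr(x\star y)=\omega(x\star y\star\Id_A)$.

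Let $f_1,\dots,f_l:X\to A$ be isometries with orthogonal ranges, and $g_i=m(f_i\ot A)$. Then $g_ig_j^*=(f_if_j^*)\star\Id_A=\delta_{ij}d(X)a^{-1}\Id_A$. Hence $X\ot A$ contains $l$ orthogonal copies of $A$, and $l\leq d(X)$.
\end{proof}

\begin{lemma}\label{le:gap}
Let $q\neq0$ be a selfadjoint idempotent of the convolution algebra. If $A$ and $A'$ are not isomorphic as algebras, then $\omega(q)^2>aa'$.
\end{lemma}

\begin{proof}
We have $\omega(q)=\|q\|_2^2$, by \eqref{eq:omega}. Since $\Delta'$ is an isometry, \eqref{eq:conv} gives
\begin{equation}\label{eq:young}
\|q\|_2^2=\|\Delta'^*(q\ot q)\Delta\|_2^2\leq\|(q\ot q)\Delta\|_2^2=\tr\bigl((q^*q)\star(q^*q)\bigr)=\|q\|_2^4/a.
\end{equation}
So $\omega(q)\geq a$. The same argument, applied to $q^*$, shows that $\omega(q)\geq a'$.

Suppose that $\omega(q)^2=aa'$. Then $a=a'=\omega(q)$, and we have equality in \eqref{eq:young}. Thus $(q\ot q)\Delta$ factors through $\Delta'$, which means that $(q\ot q)\Delta=\Delta'q$. Therefore $q^*:A'\to A$ is multiplicative. Its kernel is a proper right ideal, hence zero. As $a=a'$, $q^*$ is an isomorphism of algebras.
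\end{proof}

\section{Towers of Hilbert spaces}\label{se:2}
Both of our main theorems will be deduced from the Proposition in this Section.

\begin{definition}\label{de:tower}
A tower for a set $\Xc$, starting at $s$ and with errors $\epsilon_t$, consists of finite dimensional Hilbert spaces $V_t$, linear maps $L_t:V_t\to V_{t+1}$ and unit vectors $v_t(x)\in V_t$, for $t\geq s$ and $x\in\Xc$, such that the following conditions hold.
\begin{itemize}
\item[(T1)] For all $t$ and $x$, there is a number $\lambda>0$ such that
\[
L_t^*v_{t+1}(x)=\lambda v_t(x),\qquad\|L_tv_t(x)-\lambda v_{t+1}(x)\|\leq\lambda\epsilon_t.
\]
\item[(T2)] If $x\neq y$, then $\la v_{2t}(x),v_{2t}(y)\ra\to0$ as $t\to\infty$.
\end{itemize}
\end{definition}

The number $\lambda$ may depend on $x$, but the map $L_t$ may not. No bound on the norm of $L_t$ is required.

\begin{proposition}\label{pr:tower}
If $\Xc$ has a tower with $\epsilon=\sum_{t\geq s}\epsilon_t<1$, then
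\[
|\Xc|\leq(1-\epsilon)^{-2}\dim V_s.
\]
In particular, $|\Xc|\leq8\dim V_s$ if $\epsilon\leq2^{-5/2}/(1-2^{-1/2})=0.603\ldots$
\end{proposition}

\begin{proof}
Let $L_t=U_t|L_t|$ be the polar decomposition, and $R=(L_tL_t^*)^{1/2}=U_tL_t^*$. Fix $x$, and write $v=v_t(x)$ and $w=v_{t+1}(x)$. By (T1), $U_tv=\lambda^{-1}Rw$ and $L_tv=\lambda^{-1}R^2w$. Since $|z-1|\leq|z^2-1|$ for $z\geq0$, the spectral theorem yields
\[
\|U_tv-w\|=\|(\lambda^{-1}R-1)w\|\leq\|(\lambda^{-2}R^2-1)w\|\leq\epsilon_t.
\]
The $U_t$ are contractions. Hence, for $T>s$, the map $U=U_{T-1}\cdots U_s$ satisfies $\|Uv_s(x)-v_T(x)\|\leq\epsilon$ for all $x$. Let $\Pi$ be the orthogonal projection onto the image of $U$. Its rank is at most $\dim V_s$, and $\|\Pi v_T(x)\|\geq1-\epsilon$.

Take distinct $x_1,\dots,x_N\in\Xc$, and let $G_T$ be the Gram matrix of the vectors $v_T(x_i)$. The sum of the projections onto these vectors has operator norm $\|G_T\|$, so
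\[
N(1-\epsilon)^2\leq\sum_i\|\Pi v_T(x_i)\|^2\leq\|G_T\|\dim V_s.
\]
By (T2), $\|G_T\|\to1$ as $T\to\infty$ through even values.
\end{proof}

\section{Subalgebras of a separable algebra}\label{se:3}
In this Section, $A$ is a connected Q-system of dimension $a$, and $P=\Cc(A,A)$, viewed as a $C^*$-algebra under composition. We give $P^{\ot l}$ the trace $\Tr=\tr^{\ot l}$ and the inner product $\la x,y\ra=\Tr(y^*x)$.

\subsection{Subalgebras versus projections}
Let $B$ be a subalgebra of $A$, $p\in P$ the orthogonal projection onto $B$, and $b=\tr(p)=d(B)$. The next Lemma says that $p$ is a biprojection in the sense of Bisch \cite{bisch}; see also \cite{liu}.

\begin{lemma}\label{le:bip}
$p\star p=(b/a)p$ and $p^\vee=p$.
\end{lemma}

\begin{proof}
Since $B$ is a subalgebra, $m(p\ot p)=pm(p\ot p)$, hence $p\star p=p(p\star p)p$. Moreover $p\star p\leq p\star\Id_A=(b/a)\Id_A$. So $p\star p\leq(b/a)p$, and equality holds since the two sides have the same trace, by \eqref{eq:conv}. From $p\eta=\eta$ we obtain $\omega(p)=a$, and then $\tr(p^\vee p)=\omega(p\star p)=b$. As $p$ and $p^\vee$ are orthogonal projections of trace $b$, they coincide.
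\end{proof}

For $l\geq1$, define $\delta_l:P\to P^{\ot l}$ by
\begin{equation}\label{eq:delta}
\Tr\bigl(\delta_l(z)(x_1\ot\cdots\ot x_l)\bigr)=a^{l-1}\tr\bigl(z(x_1\star\cdots\star x_l)\bigr).
\end{equation}
Iterated convolution is compression by the iterated comultiplication, so it is a positive map $P^{\ot l}\to P$. Hence $\delta_l$ is positive. It is unital by \eqref{eq:conv}.

\begin{lemma}\label{le:absorb}
Let $p'$ be either $p^{\ot l}$, or the tensor obtained from $p^{\ot l}$ on replacing one factor by $\Id_A$. Then $\delta_l(p)p'=p^{\ot l}$.
\end{lemma}

\begin{proof}
In both cases $\Tr(\delta_l(p)p')=b^l=\Tr(p^{\ot l})$, by \eqref{eq:conv}, \eqref{eq:delta} and Lemma \ref{le:bip}. Thus $(1-\delta_l(p))p^{\ot l}$ and $\delta_l(p)(p'-p^{\ot l})$ have trace zero. Each of them is a product of two positive elements, and therefore vanishes.
\end{proof}

\subsection{Iterated Casimir elements}
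Let $e=a^{-1}\eta\va$ be the projection onto $\one\subset A$. Then $0\leq\delta_l(e)\leq1$, and
\[
\Tr\bigl(\delta_l(e)(x_1\ot\cdots\ot x_l)\bigr)=a^{l-2}\omega(x_1\star\cdots\star x_l).
\]
In particular, $\delta_2(e)$ is the Casimir element of the convolution algebra for the form $\omega$. The expression above is cyclically symmetric, so \eqref{eq:omega} gives the following rule.
\begin{itemize}
\item[(C)] Let $z=p$ or $z=\Id_A$. If we multiply one factor of $\delta_l(e)$ by $z$ and apply $\tr$ to that factor, we obtain $\delta_{l-1}(z)$, with its factors cyclically permuted.
\end{itemize}
For $l=1$ this holds with $\delta_0(z)=1$, because $\tr(ez)=1$.

Number the factors of $P^{\ot(t+1)}$ by $0,1,\dots,t$. For $I\subseteq\{1,\dots,t\}$, let $T_I$ be the element which is $\delta_{|I|+1}(e)$ in the factors $\{0\}\cup I$, and the identity in the other ones. It does not depend on $B$. We write $\tr_i$ for the partial trace over the factor $i$.

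\begin{proposition}\label{pr:indep}
We have $\tr_0(T_I\,p^{\ot(t+1)})=p^{\ot t}$. The $2^t$ vectors
\[
T_I(\Id_A\ot p^{\ot t})-b^{-1}p^{\ot(t+1)}
\]
are pairwise orthogonal, and have squared norm at most $b^t$.
\end{proposition}

\begin{proof}
The first formula follows from (C) and Lemma \ref{le:absorb}. Put $u_I=T_I(\Id_A\ot p^{\ot t})$ and $w=b^{-1}p^{\ot(t+1)}$. The first formula shows that
\[
\la u_I,w\ra=b^{t-1}=\la w,w\ra.
\]
Using $T_I^2\leq T_I$ and (C) with $z=\Id_A$, we find that
\[
\|u_I-w\|^2\leq\|u_I\|^2\leq\Tr\bigl(T_I(\Id_A\ot p^{\ot t})\bigr)=b^t.
\]

Now let $I\neq J$. We may assume that there is an $i\in I\setminus J$. To compute
\[
\la u_I,u_J\ra=\Tr\bigl(T_JT_I(\Id_A\ot p^{\ot t})\bigr),
\]
we first apply $\tr_i$, noting that $T_J$ is the identity in the factor $i$. By (C), $T_I$ is replaced by $\delta_{|I|}(p)$, placed in some order in the factors $\{0\}\cup I\setminus\{i\}$. By Lemma \ref{le:absorb}, its product with $\Id_A\ot p^{\ot(t-1)}$ is $p^{\ot t}$. So $\la u_I,u_J\ra$ is the trace of $T_J\,p^{\ot t}$ over the $t$ remaining factors. This is $b^{t-1}$, again by the first formula. Consequently $\la u_I-w,u_J-w\ra=0$.
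\end{proof}

\subsection{The number of subalgebras}
\begin{theorem}\label{th:sub}
Let $A$ be a connected separable algebra in a unitary tensor category, and $k=\dim\Cc(A,A)$, so that $k\leq d(A)$. For every real number $r\geq1$, $A$ has at most
\[
k^{\log_2r+9}
\]
subalgebras of dimension at most $r$.
\end{theorem}

\begin{proof}
We may assume that $A$ is a Q-system, and that $k\geq2$, since otherwise $A=\one$. Let $\Xc$ be the set of subalgebras $B$ with $b\leq r$, and put
\[
V_t=P^{\ot t},\qquad v_t(B)=b^{-t/2}p^{\ot t},\qquad L_t(y)=2^{-t}\sum_IT_I(\Id_A\ot y).
\]
Then $L_t^*(y)=2^{-t}\sum_I\tr_0(T_Iy)$, and Proposition \ref{pr:indep} tells us that
\[
L_t^*v_{t+1}(B)=b^{-1/2}v_t(B),\qquad\|L_tv_t(B)-b^{-1/2}v_{t+1}(B)\|^2\leq2^{-t}.
\]
So (T1) holds with $\epsilon_t=(r2^{-t})^{1/2}$. Distinct nonzero projections are not proportional, and $\la v_t(B),v_t(B')\ra=\la v_1(B),v_1(B')\ra^t$, so (T2) holds as well. We apply Proposition \ref{pr:tower} with $s=\lceil\log_2r\rceil+5$, and obtain $|\Xc|\leq8k^s\leq k^{\log_2r+9}$.
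\end{proof}

\section{Separable algebras versus surfaces}\label{se:4}
Two separable algebras need not lie in a common connected algebra, and nonisomorphic ones can have the same underlying object. To count them we need vectors that remember the multiplication. We obtain these by drawing the algebra on a surface. All manifolds in this Section are compact and oriented.

\subsection{Graphs on handlebodies}
By a handlebody we mean a disjoint union of $3$-balls with $1$-handles attached. A $\Cc$-graph on a surface is an embedded string diagram, with strands labelled by objects and coupons labelled by morphisms of $\Cc$.

By \cite{cgpt}, applied to the ordinary trace of $\Cc$, one can assign a number $Z(W,\Gamma)$ to every $\Cc$-graph $\Gamma$ on the boundary of a handlebody $W$, with the following properties.
\begin{itemize}
\item[(Z1)] $Z$ is invariant under orientation preserving diffeomorphisms and multiplicative under disjoint unions. On a ball, it is the usual evaluation of a diagram on the sphere.
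\item[(Z2)] Let $E\subset W$ be a properly embedded disc whose boundary is transverse to $\Gamma$, and $X$ the tensor product of the labels met by $\partial E$. Cut $W$ along $E$, and close the loose strands on the two copies of $E$ by corresponding members of dual bases of $\Cc(\one,X)$ and $\Cc(X,\one)$. The sum of the resulting values is $Z(W,\Gamma)$.
\end{itemize}
For fusion categories, this is the Turaev--Viro invariant of a handlebody, suitably normalized. Cutting discs can be moved off any given disc in $\partial W$, so $Z$ respects the local relations of the graphical calculus.

Let $A$ be a connected Q-system of dimension $a$, and $\Omega\subset\partial W$ a subsurface without closed components. Choose a spine of $\Omega$, label its edges by $A$, and label its vertices by $m,\Delta,\eta,\va$. The resulting graph is called the $A$-network of $\Omega$, compare \cite{frs}. Since $A$ is a symmetric Frobenius algebra, it depends, modulo local relations, only on the isotopy class of $\Omega$. Since $m\Delta=\Id_A$, it does not change if we remove a small open disc from $\Omega$. We denote its value by $Z(W,\Omega)$.

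As $A$ is connected, $\eta$ and $a^{-1}\va$ are dual bases. Thus (Z2) has the following special case.
\begin{itemize}
\item[(Z3)] If $\partial E$ meets $\Omega$ in a single arc, and meets no other part of the graph, then the value of the graph is $a^{-1}$ times the value obtained after cutting $W$ and $\Omega$ along $E$.
\end{itemize}

\begin{lemma}\label{le:bridge}
Assume that $\partial E\cap\Omega$ is a single arc $\sigma$, properly embedded in $\Omega$. Let $\Omega^+$ be the union of $\Omega$ and a thin band along $\partial E\setminus\sigma$. Then $Z(W,\Omega^+)=Z(W,\Omega)$.
\end{lemma}

\begin{proof}
Take a neighbourhood $E\times[-3,3]$ of $E$ that meets $\Omega$ in $\sigma\times[-3,3]$. We may assume that $\Omega^+=\Omega\cup(\partial E\times[-1,1])$. Apply (Z3) to both networks, with the disc $E\times\{2\}$.

After the cut, $\partial E\times[1,2]$ and the adjacent copy of $E\times\{2\}$ form a disc in the new boundary. Removing the tab $\sigma\times[1,2]$ from it leaves a disc that is a hole in the cut surface $\Omega^+$. We fill in this hole, which does not change the value. The strip $\sigma\times[-3,-1]$ now ends in a disc, so the resulting surface is isotopic to the cut surface $\Omega$.
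\end{proof}

\subsection{The Hilbert space of a surface}
Fix a finite set $\Sigma$ of pairwise nonisomorphic simple objects, containing $\one$, and put
\[
D=\sum_{X\in\Sigma}d(X)^2,\qquad Y=\bigoplus_{X\in\Sigma}X^{\oplus\lfloor d(X)\rfloor}.
\]
An algebra is supported on $\Sigma$ if all its simple summands are isomorphic to members of $\Sigma$. If $A$ is a connected Q-system supported on $\Sigma$, then Lemma \ref{le:conv} allows us to fix an isometry $j_A:A\to Y$. In particular, $d(A)\leq D$.

A marked surface is a connected surface $S$ together with an interval $\iota\subset\partial S$. We consider linear combinations of $\Cc$-graphs on $S$ that reach $\partial S$ in a single strand, labelled by $Y$ and ending in $\iota$. Given two such graphs, draw $\Gamma$ on $S\times\{1\}$, draw the mirror image of $\Gamma'$, with adjoint coupons, on $S\times\{0\}$, and join the two ends along $\iota\times[0,1]$. Let $\la\Gamma,\Gamma'\ra_S$ be the value of this graph on the handlebody $S\times[0,1]$.

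We denote by $[S]_A$ the $A$-network of $S$, with one additional strand running to $\iota$, where it is composed with $j_A$. An $A$-network is its own mirror image and $j_A^*j_A=\Id_A$. Hence $\la[S]_A,[S]_A\ra_S$ is the value of the $A$-network of $(S\times\{0,1\})\cup(\iota\times[0,1])$.

\begin{lemma}\label{le:pos}
The form $\la-,-\ra_S$ is positive semidefinite. If $S$ is a disc with $k$ bands, then, modulo null vectors, the $[S]_A$ span a space of dimension at most $D^k$.
\end{lemma}

\begin{proof}
Apply (Z2) to the discs $c\times[0,1]$, where $c$ runs through the cocores of the bands. If $\Gamma$ and $\Gamma'$ cross $c$ with total labels $X$ and $X'$, we need dual bases of $\Cc(X',X)$ and $\Cc(X,X')$ for the trace pairing. We can take the morphisms $\alpha\beta^*$ and $d(U)^{-1}\beta\alpha^*$, where $U$ is simple, and $\alpha:U\to X$ and $\beta:U\to X'$ run through maximal families of isometries with orthogonal ranges. This leads to
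\[
\la\Gamma,\Gamma'\ra_S=\sum_{U=(U_1,\dots,U_k)}\frac{\tr(\Gamma'^{\,*}_U\Gamma_U)}{d(U_1)\cdots d(U_k)}.
\]
Here $\Gamma_U\in\Cc(X_U,Y)$ depends linearly on $\Gamma$ alone, and $X_U$ is the tensor product of the $U_i$ and their duals, in the order in which the bands are attached. So the form is positive semidefinite.

If $\Gamma=[S]_A$, then $\Gamma_U=0$ unless $U\in\Sigma^k$. The definition of $Y$ gives $\dim\Cc(X_U,Y)\leq d(X_U)=\prod_id(U_i)^2$, and the sum of these numbers over $\Sigma^k$ is $D^k$.
\end{proof}

From now on we work modulo null vectors. A cutting arc in $S$ is a properly embedded arc $\alpha$, disjoint from $\iota$, such that the complement $S_\alpha$ of a thin neighbourhood of $\alpha$ is connected. Then $S_\alpha$ is a marked surface. By (Z2), applied to $\alpha\times[0,1]$, graphs on $S_\alpha$ have the same inner product on $S_\alpha$ as on $S$. By (Z3), applied to the same disc,
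\begin{equation}\label{eq:res}
\la\Gamma,[S]_A\ra_S=a^{-1}\la\Gamma,[S_\alpha]_A\ra_{S_\alpha},
\end{equation}
for every graph $\Gamma$ on $S_\alpha$.

A loop in $S$ is a properly embedded arc with both ends in the interior of $\iota$. Two cutting arcs are called independent if some loop crosses one of them exactly once and is disjoint from the other. Independent arcs are allowed to cross each other.

\begin{proposition}\label{pr:orth}
Let $S$ be a disc with $k$ bands. Then $\|[S]_A\|^2=a^{1-k}$. For every cutting arc $\alpha$,
\[
\|[S_\alpha]_A-[S]_A\|^2=(a-1)\|[S]_A\|^2.
\]
If $\alpha$ and $\beta$ are independent, then $[S_\alpha]_A-[S]_A$ and $[S_\beta]_A-[S]_A$ are orthogonal.
\end{proposition}

\begin{proof}
We drop the subscript $A$. Let $S'$ be $S$ or $S_\beta$, and suppose that a loop $c\subset S'$ crosses $\alpha$ exactly once. The number $\la[S_\alpha],[S']\ra$ is the value of the $A$-network of
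\[
\Omega=(S_\alpha\times\{1\})\cup(\iota\times[0,1])\cup(S'\times\{0\}).
\]
The boundary of the disc $c\times[0,1]$ lies in $\Omega$, except for the short interval where it crosses $\alpha\times\{1\}$. Adding a band along this interval turns $S_\alpha$ into a surface isotopic to $S$. By Lemma \ref{le:bridge},
\begin{equation}\label{eq:bridge}
\la[S_\alpha],[S']\ra=\la[S],[S']\ra.
\end{equation}

As $S_\alpha$ is connected, there is always a loop crossing $\alpha$ exactly once. So \eqref{eq:bridge} holds for $S'=S$, and together with \eqref{eq:res} it gives
\[
\|[S]\|^2=\la[S_\alpha],[S]\ra=a^{-1}\|[S_\alpha]\|^2.
\]
The second assertion follows. So does the first, by induction on $k$, since the value for a disc is $\va\eta=a$. Finally, if $\alpha$ and $\beta$ are independent, we may assume that \eqref{eq:bridge} holds for $S'=S_\beta$. Then $\la[S_\alpha],[S_\beta]\ra=\|[S]\|^2$, which is the required orthogonality.
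\end{proof}

\subsection{Surfaces of growing genus}
Let $S^{2g}$ and $S^{2g+1}$ be marked surfaces of genus $g$, with one and two boundary components respectively. Then $S^k$ is a disc with $k$ bands.

\begin{lemma}\label{le:arcs}
Let $g=\lfloor k/2\rfloor$. The surface $S=S^{k+1}$ contains $2^g$ pairwise independent cutting arcs $\alpha_I$ such that $S_{\alpha_I}\cong S^k$ as marked surfaces.
\end{lemma}

\begin{proof}
Choose one cutting arc $\alpha$ with $S_\alpha\cong S^k$. The surface $S_\alpha$ arises from a disc or an annulus by adding $g$ handles. In this disc or annulus, draw $g$ disjoint paths from one side of $\alpha$ to $\iota$. We may assume that the $i$th handle, a torus with one hole, is attached at the midpoint of the $i$th path.

In the $i$th handle, choose simple closed curves $x_i$ and $y_i$ that meet once. Their complement in the handle is an annulus. So we can prolong the two halves of the $i$th path to disjoint paths $\rho_i$, from $\alpha$ to $x_i$, and $\tau_i$, from $\iota$ to $y_i$, which meet $x_i\cup y_i$ only at their ends.

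For $I\subseteq\{1,\dots,g\}$, let $\alpha_I$ be the band sum of $\alpha$ with the curves $x_i$, $i\in I$, along the paths $\rho_i$. Let $c_i$ be the loop that follows $\tau_i$, runs around $y_i$, and returns parallel to $\tau_i$. It crosses $\alpha_I$ exactly once if $i\in I$, and misses $\alpha_I$ otherwise. Hence the $\alpha_I$ are nonseparating and pairwise independent. They have the same endpoints as $\alpha$, so $S_{\alpha_I}$ and $S_\alpha$ have the same Euler characteristic and the same number of boundary components. The last assertion follows from the classification of surfaces.
\end{proof}

By Proposition \ref{pr:orth}, $v_k(A)=a^{(k-1)/2}[S^k]_A$ is a unit vector.

\begin{proposition}\label{pr:limit}
Let $A$ and $A'$ be connected Q-systems supported on $\Sigma$. If they are not isomorphic as algebras, then $\la v_{2g}(A),v_{2g}(A')\ra\to0$ as $g\to\infty$.
\end{proposition}

\begin{proof}
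Present $S^{2g}$ as a disc with $g$ consecutive pairs of interlaced bands, and cut $S^{2g}\times[0,1]$ along the cocores. Every cutting disc meets one $A$-strand and one $A'$-strand. By \eqref{eq:omega}, rule (Z2) inserts $\sum_xx\ot x^\dagger$ on the two copies of the disc, where $x$ runs through an orthonormal basis of the convolution algebra $\Cc(A,A')$. On the remaining ball, the two networks convolve these insertions in their cyclic order. Hence
\[
\la[S^{2g}]_A,[S^{2g}]_{A'}\ra=\omega\bigl((j_{A'}^*j_A)\star h^{\star g}\bigr),\qquad h=\sum_{x,y}x\star y\star x^\dagger\star y^\dagger.
\]

On a matrix block of the convolution algebra, $\omega$ is $w$ times the matrix trace, where $w=\omega(q)$ for a minimal projection $q$ of the block. Taking the matrix units divided by $\sqrt w$ as an orthonormal basis, we see that $h$ is the scalar $w^{-2}$ on this block. Therefore $\la v_{2g}(A),v_{2g}(A')\ra$ is a fixed linear combination of the numbers $(aa'/w^2)^g$. These tend to zero, by Lemma \ref{le:gap}.
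\end{proof}

\subsection{The number of separable algebras}
\begin{theorem}\label{th:main}
Let $\Sigma$ be a finite set of pairwise nonisomorphic simple objects of a unitary tensor category, containing $\one$, and $D=\sum_{X\in\Sigma}d(X)^2$. For every real number $r\geq1$, there are at most
\[
D^{2\log_2r+19}
\]
isomorphism classes of connected separable algebras that are supported on $\Sigma$ and have dimension at most $r$. In particular, a unitary fusion category of dimension $n$ contains at most $n^{2\log_2n+19}$ connected separable algebras, up to isomorphism.
\end{theorem}

\begin{proof}
The case $\Sigma=\{\one\}$ is trivial, so let $D\geq2$. Let $\Xc$ be a finite set of pairwise nonisomorphic algebras as in the statement. We may take them to be Q-systems. Let $V_k$ be the span of the $v_k(A)$, $A\in\Xc$. Then $\dim V_k\leq D^k$ by Lemma \ref{le:pos}, and (T2) holds by Proposition \ref{pr:limit}.

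Let $g=\lfloor k/2\rfloor$ and $S=S^{k+1}$. For each arc $\alpha_I$ of Lemma \ref{le:arcs}, choose an orientation preserving diffeomorphism of marked surfaces $\varphi_I:S^k\to S_{\alpha_I}$. It sends graphs on $S^k$ isometrically to graphs on $S$, and sends $[S^k]_A$ to $[S_{\alpha_I}]_A$, for every $A$. Define $L_k:V_k\to V_{k+1}$ as $2^{-g}\sum_I\varphi_I$, followed by the orthogonal projection onto $V_{k+1}$.

By \eqref{eq:res}, $L_k^*[S]_A=a^{-1}[S^k]_A$, that is,
\[
L_k^*v_{k+1}(A)=a^{-1/2}v_k(A).
\]
By Proposition \ref{pr:orth}, the $2^g$ vectors $a^{1/2}\varphi_Iv_k(A)-v_{k+1}(A)$ are pairwise orthogonal, of squared norm $a-1$. Averaging and projecting, we obtain
\[
\|a^{1/2}L_kv_k(A)-v_{k+1}(A)\|^2\leq(a-1)2^{-g}.
\]
So (T1) holds with $\epsilon_k=(r2^{-\lfloor k/2\rfloor})^{1/2}$.

We start the tower at $s=2\lceil\log_2r\rceil+14$. Then $\sum_{k\geq s}\epsilon_k\leq2\cdot2^{-7/2}/(1-2^{-1/2})$, and Proposition \ref{pr:tower} gives $|\Xc|\leq8D^s\leq D^{2\log_2r+19}$. For the last assertion, recall that a connected separable algebra supported on $\Sigma$ has dimension at most $D$.
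\end{proof}

\section{Module categories, Hopf algebras and subfactors}\label{se:5}
We write $N(n)=n^{2\log_2n+19}$. Recall from \cite{ostrik} that an indecomposable semisimple module category over a fusion category, together with a simple object in it, is recovered as the category of modules over the internal endomorphism algebra of that object. This algebra is connected. In characteristic zero, an algebra in a fusion category is separable as soon as its category of modules is semisimple \cite{dss}.

\begin{corollary}\label{co:fusion}
Let $\Cc$ and $\Cc'$ be unitary fusion categories, of dimensions $n$ and $n'$.
\begin{itemize}
\item[(i)] $\Cc$ has at most $N(n)$ indecomposable semisimple module categories, up to equivalence.
\item[(ii)] There are at most $N(nn')$ tensor functors $\Cc\to\Cc'$, up to monoidal isomorphism.
\item[(iii)] The Brauer--Picard group of $\Cc$ has order at most $N(n^2)$.
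\end{itemize}
The module categories and the functors are not assumed to be unitary.
\end{corollary}

\begin{proof}
(i) follows from Theorem \ref{th:main}. So does (iii), since invertible bimodule categories are indecomposable module categories over $\Cc\boxtimes\Cc^{\rm rev}$.

(ii) A tensor functor $F$ makes $\Cc'$ into an indecomposable module category over $\Cc\boxtimes\Cc'^{\,\rm rev}$. Let $A_F$ be the internal endomorphism algebra of $\one\in\Cc'$. An isomorphism $A_F\cong A_G$ gives an equivalence of the two bimodule categories that fixes $\one$. As a right $\Cc'$-module functor, this equivalence is isomorphic to the identity. Its left module structure is then a monoidal isomorphism $F\cong G$.
\end{proof}

We can now return to the categories studied in \cite{bct}.

\begin{corollary}
Let $\Cc$ be a unitary fusion category of dimension $n$. There is a list of at most $N(n)$ module categories with the following property. For every cowreath $(A,X,\psi)$ in $\Cc$ with $A$ separable and $(X,\psi)$ coseparable, the category $\Cc(\psi)_A^X$ of entwined modules is a direct sum of members of the list.
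\end{corollary}

\begin{proof}
By \cite[Sec.~3]{bct}, entwined modules are the modules over a wreath product algebra. By \cite[Sec.~6]{bct}, this algebra is a separable extension of $A$, so it is separable. Its category of modules is therefore semisimple, and we can apply Corollary \ref{co:fusion} (i).
\end{proof}

\begin{corollary}\label{co:hopf}
Let $H$ be a semisimple complex Hopf algebra of dimension $n$ whose category of finite dimensional left comodules admits a unitary structure. Then $H$ has at most $n^{\log_2n+9}$ left coideal subalgebras, and at most $N(n)$ left Galois objects up to isomorphism.
\end{corollary}

\begin{proof}
A Galois object, and in particular $H$ itself, is a connected algebra in the category of comodules. Its category of modules is equivalent to the category of vector spaces, so it is separable. The subalgebras of $H$ in this category are the left coideal subalgebras. Now apply Theorems \ref{th:sub} and \ref{th:main}.
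\end{proof}

The hypothesis holds for Kac algebras. Every weakly group-theoretical fusion category has a unitary structure \cite{ghr}, so it also holds when $H$ is weakly group-theoretical. For the same reason, Corollary \ref{co:fusion} applies to the representations of a weakly group-theoretical semisimple quasi-Hopf algebra of dimension $n$.

\begin{corollary}
Let $M_0\subset M_1$ be an irreducible subfactor of finite index $n$. There are at most $n^{\log_2r+9}$ intermediate subfactors $Q$ with $[Q:M_0]\leq r$, and at most $n^{\log_2n+9}$ intermediate subfactors in total.
\end{corollary}

\begin{proof}
The inclusion defines a connected Q-system of dimension $n$ in the category of $M_0$-bimodules of finite index. Distinct intermediate subfactors $Q$ give distinct subalgebras, of dimension $[Q:M_0]$, see \cite{bisch,longo}. The result follows from Theorem \ref{th:sub}.
\end{proof}

\begin{remark}
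Let $G=(\mathbb Z/2)^l$ and $n=2^l$, and let $\Cc$ be the category of $G$-graded vector spaces. For $r=2^j\leq n$, the algebra $\CC G$ has at least $2^{j(l-j)}=(n/r)^{\log_2r}$ subalgebras of dimension $r$, coming from the subgroups of order $r$. Letting first $l$ and then $j$ tend to infinity, we see that the coefficient of $\log_2r$ in Theorem \ref{th:sub} cannot be lowered. For even $l$ and $j=l/2$, we obtain at least $n^{(\log_2n)/4}$ subalgebras.

The twisted group algebras of $G$ give $2^{l(l-1)/2}=n^{(\log_2n-1)/2}$ nonisomorphic connected separable algebras in $\Cc$. Thus the exponent in the last assertion of Theorem \ref{th:main} is asymptotically optimal up to a factor of at most $4$.
\end{remark}

\end{document}
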